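\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Emp}[Thm]{}

\newcommand{\on}{\operatorname}
\newcommand{\ov}{\overline}
\newcommand{\Fr}{\on{Fr}}
\newcommand{\Tr}{\on{Tr}}
\newcommand{\Shv}{\on{Shv}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Crys}{\on{Crys}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\Spf}{\on{Spf}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Ql}{\ov{\mathbb Q}_\ell}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
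\newcommand{\fa}{\mathfrak a}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fB}{\mathfrak B}
\newcommand{\sm}{\smallsetminus}

\begin{document}

\title[A Lefschetz formula for local systems]{A Lefschetz formula for the number of local systems on a smooth variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On any smooth variety over a finite field, consider the irreducible $\ell$-adic local systems of given rank whose ramification is bounded by a given alteration. We prove that the number of those fixed by the $m$-th power of Frobenius has the form $\sum a_i\alpha_i^m$. The variety may have any dimension and need not lift to characteristic zero, and the ramification may be wild. This answers a question of Abe and Yu.

As a consequence, we obtain a Lefschetz formula for the dimension of the categorical trace of Frobenius. The main step is to show that the isocrystals on an ample curve which extend to the ambient surface form a Zariski closed subset of a $p$-adic moduli space.
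\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\begin{Emp}
Let $k=\mathbb F_q$ have characteristic $p$, and let $\ell\neq p$ be a prime. Let $U$ be a smooth, separated, geometrically connected variety over $k$. We write $\ov U=U\otimes\ov k$ and denote the geometric Frobenius by $\Fr$. A \emph{local system} is a lisse $\Ql$-sheaf.

\smallskip
(a) Every constructible Weil sheaf has a Chern character in the categorical trace $\Tr(\Shv(\ov U),\Fr_*)$. Gaitsgory and Varshavsky \cite{GV} proved that the local terms map, which goes from this trace to functions on $U(k)$, takes the Chern character to Grothendieck's trace function.

\smallskip
(b) The trace records more than functions: it counts sheaves. Let $\Sigma$ be a $\Fr$-stable set of irreducible local systems on $\ov U$, each of which is \emph{periodic}, that is, fixed by a power of $\Fr$. Let $\Shv(\ov U)_\Sigma$ be the subcategory they generate. Then $\Tr(\Shv(\ov U)_\Sigma,\Fr^m_*)$ lies in degree zero and has a basis indexed by the members of $\Sigma$ fixed by $\Fr^m$ (Proposition~\ref{P:trace}).

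\smallskip
(c) A function $N$ on the positive integers is \emph{of Lefschetz type} if there are finitely many integers $a_i$ and algebraic integers $\alpha_i$ with
\[
N(m)=\sum_i a_i\alpha_i^m\qquad\text{for all }m\geq1 .
\]
The Grothendieck--Lefschetz formula shows that the number of points of $U$ over $\mathbb F_{q^m}$ is such a function. Our goal is to prove the same for the number of local systems fixed by $\Fr^m$.
\end{Emp}

\begin{Emp}
{\bf Earlier work.}

\smallskip
(a) Drinfeld \cite{Dr1} found a formula of this type in rank two on a projective curve, and Deligne \cite{De2} conjectured one for all curves and all ranks. Yu \cite{Yu} proved the conjecture for projective curves; see \cite{DF} for a ramified case. These proofs count automorphic forms, which are not available in higher dimension.

\smallskip
(b) Deligne also proposed to count crystalline companions, as fixed points on a moduli space of connections on a lift. Abe and Yu \cite{AY1,AY2} have carried this out for tame local systems on $X\sm D$, provided that the smooth projective variety $X$ lifts to characteristic zero together with the normal crossings divisor $D$. They ask whether the counting result holds when there is no lift \cite[\S1.2.1]{AY2}. Passing to a cover does not settle this, since some varieties are not dominated by any liftable one \cite{vD}.
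\end{Emp}

\begin{Emp}
{\bf Restriction to a curve.} A \emph{pair} $(X,D)$ is a smooth projective $k$-scheme with a simple normal crossings divisor, possibly empty. Fix $n\geq1$.

\smallskip
(a) A pair $(C,D_C)$ of dimension one always lifts. Abe and Yu attach to a lift a quasi-compact rigid space $T$ with an endomorphism $V$ (Theorem~\ref{T:AY}). The points of $T$ are semisimple logarithmic connections of rank $n$, and $V$ is Frobenius pullback. Let $T^{\red}\subseteq T$ be the locus of reducible connections.

\smallskip
(b) Our main technical result locates inside $T$ the isocrystals that come from a surface containing $C$. It uses no lift of the surface.
\end{Emp}

\begin{Thm}\label{T:closed}
Let $(X,D)$ be a geometrically connected pair of dimension two, and let $H$ be an ample divisor. Let $B\subseteq X\sm D$ be a smooth projective curve, possibly empty or disconnected. Let $C\in|eH|$ be a smooth curve transversal to $D$, with $e$ sufficiently large, and let $T$ be the space attached to $(C,C\cap D)$.

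Then there is a Zariski closed subset $Z$ with $T^{\red}\subseteq Z\subseteq T$ and $V(Z)\subseteq Z$ such that, for every $m\geq1$, restriction to $C$ is a bijection between

\smallskip
\noindent{\em(i)} the isomorphism classes of rank $n$ isocrystals $E$ on $(X,D)$ such that $\Fr^{m*}E\simeq E$, $E|_C$ is irreducible and $E|_B$ is trivial, and

\smallskip
\noindent{\em(ii)} the fixed points of $V^m$ in $Z\sm T^{\red}$.
\end{Thm}

\begin{Emp}\label{E:ram}
{\bf Bounding the ramification.}

\smallskip
(a) A \emph{Galois alteration} of $U$ consists of a connected pair $(Y,D_Y)$, a finite group $G$ acting on it, and a $G$-invariant proper surjective morphism $f:Y\sm D_Y\to U$ such that $k(Y)^G$ is finite and purely inseparable over $k(U)$. By de Jong \cite[\S5]{dJ}, every finite \'etale cover of $U$ by a connected variety is dominated by a Galois alteration.

\smallskip
(b) Let $\on{Loc}_n(U,f)$ be the set of isomorphism classes of irreducible rank $n$ local systems on $\ov U$ whose pullback under $f$ has unipotent monodromy along $D_Y$. By Grothendieck's monodromy theorem, every periodic irreducible local system of rank $n$ lies in $\on{Loc}_n(U,f)$ for some $f$.

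\smallskip
(c) If $U=X\sm D$ for a pair $(X,D)$, we may take $f=\on{id}$. In particular, for projective $U$ we obtain the set of all irreducible local systems of rank $n$.
\end{Emp}

From Theorem~\ref{T:closed} we deduce the following.

\begin{Thm}\label{T:main}
For every $U$, every Galois alteration $f$ and every $n\geq1$, the number
\[
N(m)=\#\{\mathcal L\in\on{Loc}_n(U,f)\ :\ \Fr^{m*}\mathcal L\simeq\mathcal L\}
\]
is finite, independent of $\ell$, and of Lefschetz type as a function of $m$.

In particular, this holds for the number of all irreducible rank $n$ local systems fixed by $\Fr^m$ on an arbitrary smooth projective variety.
\end{Thm}

Together with Proposition~\ref{P:trace}, this gives:

\begin{Cor}
Let $\Sigma$ be the set of periodic members of $\on{Loc}_n(U,f)$. Then the function $m\mapsto\dim\Tr(\Shv(\ov U)_\Sigma,\Fr^m_*)$ is of Lefschetz type.
\end{Cor}

\begin{Emp}
{\bf Remarks.}

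\smallskip
(a) Deligne's conjecture for curves also predicts that the $\alpha_i$ are Weil numbers. We do not prove this.

\smallskip
(b) We rely on the preprints \cite{AY1,AY2}, only for curves, and on Kedlaya's preprint \cite{Ke3} on crystalline companions. What we use from them is stated in Theorem~\ref{T:AY} and in the proof of Lemma~\ref{L:comp}.

\smallskip
(c) Moduli stacks of crystals are studied in \cite{Ke3} and \cite{OS}. The use of Langton's algorithm for crystals comes from Esnault and Shiho \cite{ES}. Proposition~\ref{P:ff} is a variant of the Lefschetz theorem of Abe and Esnault \cite[Theorem~2.4]{AE}. The new ingredient is the proper formal scheme of Theorem~\ref{T:proper}.
\end{Emp}

\begin{Emp}
{\bf Strategy of the proof.}

\smallskip
(i) The Godeaux--Serre construction and the tame Lefschetz theorem reduce Theorem~\ref{T:main} to unipotent monodromy on a surface. Wild ramification is absorbed into the geometry of this surface, and we have no control over whether the surface lifts.

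\smallskip
(ii) By the theory of companions and Theorem~\ref{T:closed}, it remains to count fixed points of $V^m$ on closed subsets of $T$. This is done by a trace formula in which the true local terms equal the naive ones.

\smallskip
(iii) To prove Theorem~\ref{T:closed}, take a family $\cG$ of connections on the lifted curve. We consider crystals $L$ on $X$, not necessarily locally free, together with a map $L|_C\to\cG$ satisfying a stability condition. Modulo $p$, geometric invariant theory gives a fine moduli scheme for these. Deformation theory thickens its nilpotent locus to a formal scheme.

\smallskip
(iv) This formal scheme need not be $p$-adic. However, on the closure of the locus where $L|_C\to\cG$ is an isogeny, the $p$-curvature on $X$ is controlled by the $p$-curvature on $C$. This makes the closure $p$-adic and proper, so its image is Zariski closed.
\end{Emp}

\begin{Emp}
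{\bf Plan of the paper.} Section~1 recalls crystals and companions, and Section~2 treats moduli of connections. In Section~3 we state three results on restriction to a curve and deduce Theorem~\ref{T:closed} from them. In Section~4 we deduce Theorem~\ref{T:main}. The three results are proved in Sections~5 and~6. Appendix~A computes the categorical trace.
\end{Emp}

\section{Crystals and isocrystals}

Put $W=W(k)$ and $K=W[1/p]$, and fix an algebraic closure $\ov K$. We denote by $\fo$ the ring of integers of a finite extension of $K$, which we enlarge freely, and by $\pi$ its uniformizer. A \emph{connection} on a pair is a coherent sheaf with an integrable connection having logarithmic poles along the divisor.

\begin{Emp}\label{E:crys}
{\bf Crystals.} Let $(X,D)$ be a pair.

\smallskip
(a) Choose a finite affine cover of $X$, and smooth $p$-adic formal lifts $\cU_i$ of its members together with their divisors. Let $\cU^{(\bullet)}$ be the \v Cech nerve of this cover in the logarithmic crystalline site. Its terms are completed logarithmic divided power envelopes, and they are flat over the $\cU_i$ \cite[\S6]{Ka}. For an animated $W$-algebra $R$ in which $p$ is nilpotent, put
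\[
\Crys(X,R):=\on{Tot}\,\on{Perf}(\cU^{(\bullet)}\otimes_WR).
\]
For a $p$-adically complete ring $R$ we take the limit over the rings $R/p^j$. This category is independent of the choices and functorial in $(X,D)$.

\smallskip
(b) For discrete $R$, an \emph{$R$-crystal} is an object whose values on the $\cU_i$ are $R$-flat modules in degree zero. By \cite[Theorem~6.2]{Ka}, it is a collection of flat finitely presented modules with quasi-nilpotent connection, glued by Taylor series. We do not require these modules to be locally free.

\smallskip
(c) If $pR=0$, an $R$-crystal is a flat family of connections on $X_R$ with nilpotent $p$-curvature. In this case the Hom complexes of $\Crys(X,R)$ are computed by logarithmic de Rham complexes on $X_R$ \cite[Theorem~6.4]{Ka}.
\end{Emp}

\begin{Emp}\label{E:isoc}
{\bf Isocrystals.}

\smallskip
(a) An \emph{isocrystal} of rank $n$ is an $\fo$-crystal $L$, taken up to isogeny and enlargement of $\fo$, whose values become locally free of rank $n$ after inverting $p$. We write $E=L[1/p]$ and call $L$ a \emph{lattice} in $E$. Isocrystals form a $\ov K$-linear category, and $\Fr^*$ is $\ov K$-linear.

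\smallskip
(b) The dual $L^\vee$ of an $\fo$-crystal, computed on the $\cU_i$, is again an $\fo$-crystal, and its reduction modulo $\pi$ is torsion-free. Taking double duals, we see that every isocrystal has a lattice with torsion-free reduction.

\smallskip
(c) The class of $L/\pi$ in $K_0(\ov X)$ depends only on $E$, so $E$ has Chern classes. If $\dim X=2$, we call $E$ \emph{admissible} when it has rank $n$, $c_1(E)$ is numerically trivial and $\deg\on{ch}_2(E)\geq0$. Duals and Frobenius pullbacks of admissible isocrystals are admissible.

On numerical classes of codimension $i$, the map $\Fr^*$ is $q^i$ times an automorphism of finite order. Hence every rank $n$ isocrystal with $\Fr^{m*}E\simeq E$ is admissible.

\smallskip
(d) Let $C$ be a curve and $\cC$ a smooth projective lift of the pair $(C,D_C)$ to $W$. By Grothendieck's existence theorem, isocrystals on $C$ form a full subcategory of the category of vector bundles with connection on $\cC_{\ov K}$. Such a connection is \emph{irreducible} if it has no proper nonzero invariant subbundle.
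\end{Emp}

\begin{Lem}\label{L:comp}
In the situation of Theorem~\ref{T:closed}, the set~(i) is in bijection with the set of isomorphism classes of irreducible rank $n$ local systems on $\ov X\sm\ov D$ that are unipotent along $D$, trivial on $\ov B$ and fixed by $\Fr^m$.
\end{Lem}

\begin{proof}
Fix an isomorphism of fields $\Ql\simeq\ov K$. We use three known facts.

(1) Isocrystals $E$ with an isomorphism $\Fr^{m*}E\simeq E$ are equivalent to overconvergent $F$-isocrystals on $(X\sm D)\otimes\mathbb F_{q^m}$ with unipotent monodromy along $D$. This is \cite[Theorem~6.4.5]{Ke1}, combined with the existence of lattices \cite[Theorem~5.3.1]{Sh} and the fact that a Frobenius structure forces convergence and nilpotent residues.

(2) On a smooth variety over a finite field, an irreducible lisse Weil sheaf or overconvergent $F$-isocrystal has finite determinant after a constant twist, and is then pure of weight zero. Matching the characteristic polynomials of Frobenius at closed points gives a bijection between the two kinds of irreducible objects with finite determinant. It preserves unipotence along $D$. See \cite{Laf,Ab,De3,Dr2,AE,Ke2} and \cite[Introduction]{Ke3}.

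(3) On a smooth curve, pure objects of either kind are geometrically semisimple, and the dimensions of their geometric Hom spaces are determined by the poles of $L$-functions over finite extensions of the base field \cite{De1,Ke2}. So pure companions on a curve are geometrically irreducible, or geometrically trivial, at the same time.

The tame fundamental group of $\ov C\sm\ov D$ surjects onto that of $\ov X\sm\ov D$ by \cite{EK}. Hence a tame local system is irreducible if and only if its restriction to $C$ is. It follows that an element of either set in the lemma carries a Frobenius structure that is unique up to a scalar, and that this structure makes it an irreducible object as in (2). Now (2) and (3) give the bijection.
\end{proof}

\section{Moduli of connections}

\begin{Emp}\label{E:moduli}
{\bf Semistable connections.} Let $Y$ be a polarized pair over $k$, or a lift of one to $W$.

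\smallskip
(a) A connection is \emph{semistable} if it is torsion-free and Gieseker's inequality holds for its invariant subsheaves. A nonzero invariant subsheaf of a semistable connection is \emph{critical} if it has the same reduced Hilbert polynomial. A critical subsheaf is saturated, and both it and the quotient are semistable.

\smallskip
(b) By \cite{Si} and \cite[Theorem~1.1]{La2}, the stack of semistable connections with a given Hilbert polynomial is a quotient $[Q/GL_r]$. The invariant theory quotient $M$ of $Q$ is quasi-projective, and $Q\to M$ is affine. The geometric points of $M$ correspond to direct sums of stable connections.

\smallskip
(c) The locus $M^{\nil}\subseteq M_k$ of connections with nilpotent $p$-curvature is proper over $k$, because the $p$-Hitchin morphism is proper \cite[\S5]{La3}.

\smallskip
(d) Let $S$ be a scheme of finite type over the base, and let $\cF$ be an $S$-flat coherent sheaf on $Y_S$. A \emph{framed connection} over an $S$-scheme is a flat family $L$ of semistable connections with an $\cO$-linear map $\varphi:L\to\cF$ such that, on every geometric fiber, $\varphi$ is nonzero on every critical subsheaf.
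\end{Emp}

\begin{Lem}\label{L:framed}
Framed connections have trivial automorphism group schemes. Those with a given Hilbert polynomial are represented by a scheme that is projective over $M\times S$.
\end{Lem}

\begin{proof}
Let $u$ be an endomorphism of the connection $L$ over a field, with $\varphi\circ u=0$. The image of $u$ is zero or critical, hence zero. So there are no nontrivial automorphisms, ordinary or infinitesimal.

The functor $\Hom(L,\cF)$ is represented by a linear scheme $Q'$ over $Q\times S$ \cite[III, 7.7.8]{EGA}. The scalars in $GL_r$ act trivially on $Q$ and rescale $\varphi$. Therefore $Q'$ has the same invariant functions as $Q\times S$, and $Q'/\!/GL_r$ is finite over $M\times S$.

Following King \cite{Ki}, we apply the Hilbert--Mumford criterion to the linearization given by a character; over $W$ we use \cite{Ses}. A one-parameter subgroup with a limit at $(L,\varphi)$ corresponds to a decreasing filtration $L^{\geq w}$ by subsheaves that are critical or zero, such that $\varphi(L^{\geq1})=0$. Its pairing with $\det$ is a fixed nonzero multiple of
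\[
\sum_w w\cdot\on{rk}(L^{\geq w}/L^{\geq w+1}).
\]
If $(L,\varphi)$ is framed, then $L^{\geq1}=0$, so the sum is negative unless the subgroup is trivial. If $\varphi$ kills a critical subsheaf $N$, then the filtration $L^{\geq0}=L$, $L^{\geq1}=N$, $L^{\geq2}=0$ makes the sum positive.

Thus, for one of the characters $\det^{\pm1}$, the stable and semistable loci both equal the locus of framed connections. Its quotient is projective over $Q'/\!/GL_r$, and it represents the functor because the stabilizers are trivial.
\end{proof}

\begin{Emp}
{\bf The space $T$.} Let $(C,D_C)$ be a geometrically connected pair of dimension one, with a lift $\cC$. From now on $M$ denotes the moduli space over $W$ of semistable connections on $\cC$ of rank $n$ and degree zero with nilpotent residues. Its $\ov K$-points are the semisimple rank $n$ connections with nilpotent residues. The reducible ones form a closed subset.

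The following theorem collects the results of Abe and Yu that we need. For $T$ one takes the locus where the radius of convergence is at least a fixed number close to~$1$.
\end{Emp}

\begin{Thm}[Abe--Yu]\label{T:AY}
There are a quasi-compact open subspace $T\subseteq M_K^{\mathrm{an}}$ and an \'etale endomorphism $V$ of $T$ with the following properties.

\smallskip
\noindent{\em(a)} $T$ lies in the tube of $M^{\nil}$ and contains all convergent connections. The map $V$ sends the class of $E$ to the class of $\Fr^*E$.

\smallskip
\noindent{\em(b)} For every $m\geq1$, the map $V^m$ has finitely many fixed points. Let $\cF$ be a Zariski-constructible $\mathbb Q_\ell$-sheaf on $T_{\mathbb C_p}$, with a map $a:\cF\to V^{m*}\cF$. Then $H^*_c(T_{\mathbb C_p},\cF)$ is finite-dimensional, and the endomorphism $a_!$ defined by $a$ and the trace map of $V^m$ satisfies
\[
\sum_i(-1)^i\Tr\big(a_!,H^i_c(T_{\mathbb C_p},\cF)\big)=\sum_{V^m(x)=x}\Tr(a_x,\cF_x).
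\]
\end{Thm}

The construction and part (a) are in \cite[Theorems~6.2.1, 6.4.4 and 7.1.1]{AY2}. Part (b) is the main theorem of \cite{AY1}. Its hypotheses are that $V^m$ has no fixed point on the boundary and that $1$ is not an eigenvalue of $dV^m$ at any fixed point. They are verified in \cite[\S7]{AY2}.

\begin{Emp}\label{E:curve}
{\bf The choice of the curve.} Let $(X,D)$ and $H$ be as in Theorem~\ref{T:closed}. Put $\Omega=\Omega^1_X(\log D)$, and let $F$ be the absolute Frobenius.

\smallskip
(a) Let $\fB$ be the family of semistable rank $n$ connections on geometric fibers of $X$ with $c_1$ numerically trivial and $\deg\on{ch}_2\geq0$. The maximal slopes of the underlying sheaves are bounded above \cite[Lemma~3.3]{Si}, and their Euler characteristics are bounded below. So $\fB$ is bounded by \cite[Theorem~4.4]{La1}.

\smallskip
(b) We take $e$ so large that the following two conditions hold.

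\smallskip
(C1) For $L_1,L_2\in\fB$, $\mathcal E\in\{\cO_X,\Omega\}$, $e'\geq e$ and $j\leq1$, we have
\[
H^j\big(X,\ R\mathcal Hom(L_1\otimes^{\mathbf L}L_2,\ \mathcal E(-e'H))\big)=0 .
\]

(C2) For some $b<e$, each $F^*\on{Sym}^i\Omega$ with $0\leq i\leq n$ is a subbundle of a sum of copies of $\cO(bH)$.

\smallskip
Condition (C1) holds for large $e$ by Serre duality and Serre vanishing, since the complexes $L_1\otimes^{\mathbf L}L_2$ lie in degrees $\leq0$ and form a bounded family. A curve $C$ as in Theorem~\ref{T:closed} exists for all large $e$ by \cite{Po1}. We fix such a curve and a lift $\cC$ of $(C,C\cap D)$.
\end{Emp}

\begin{Lem}\label{L:nilp}
Let $\kappa\supseteq k$ be a field, and let $L$ be a torsion-free rank $n$ connection on $X_\kappa$. If the $p$-curvature of $L|_C$ is nilpotent at the generic point of $C_\kappa$, then the $p$-curvature of $L$ is nilpotent.
\end{Lem}

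\begin{proof}
The sheaf $L$ is locally free outside a finite set. So the coefficients of the characteristic polynomial of its $p$-curvature are global sections $s_i$ of $F^*\on{Sym}^i\Omega$ on $X_\kappa$, for $1\leq i\leq n$. By assumption, $s_i$ lies in the kernel of
\[
F^*\on{Sym}^i\Omega\longrightarrow F^*\Omega^1_C(\log D)^{\otimes i}.
\]
This kernel is an extension of $(F^*\on{Sym}^{i-1}\Omega)|_C\otimes\cO_C(-pC)$ by $(F^*\on{Sym}^i\Omega)(-C)$. By (C2), neither sheaf has nonzero sections. Hence all $s_i$ vanish.
\end{proof}

\section{The extension locus}

We keep the notation of Section~\ref{E:curve}. The next two propositions will be proved in Section~\ref{S:pf1}.

\begin{Prop}\label{P:lattice}
Let $E$ be a rank $n$ isocrystal on $(X,D)$ such that $E|_C$ is irreducible.

\smallskip
\noindent{\em(a)} $E$ has a lattice $L$ such that $L/\pi$ is semistable.

\smallskip
\noindent{\em(b)} Let $\cG$ be a vector bundle with connection on $\cC_{\fo}$, and let $\varphi:E|_C\to\cG[1/p]$ be an isomorphism. Then $L$ can be chosen so that $\varphi(L|_{\cC})\subseteq\cG$ and $(L/\pi,\varphi)$ is a framed connection.
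\end{Prop}

\begin{Prop}\label{P:ff}
Let $E_1$ and $E_2$ be admissible isocrystals with irreducible restrictions to $C$. Then $\Hom(E_1,E_2)\to\Hom(E_1|_C,E_2|_C)$ is bijective.
\end{Prop}

\begin{Emp}\label{E:I}
{\bf Framed crystals.} Let $A$ be a flat $p$-adically complete $W$-algebra, topologically of finite type. Let $\cG$ be a rank $n$ vector bundle with connection on $\cC_A$ whose reduction modulo $p$ has nilpotent $p$-curvature.

\smallskip
(a) View $\cG/p$ as a sheaf on $X_{A/p}$. Consider framed connections $\varphi:L\to\cG/p$ such that the fibers of $L$ lie in $\fB$ and the induced map $L|_C\to\cG/p$ is horizontal. The conditions on Chern classes are open and closed and allow finitely many Hilbert polynomials, and horizontality is a closed condition. By Lemma~\ref{L:framed}, these framed connections are represented by a scheme $\cP$ of finite type over $A/p$.

Let $\cP^{\nil}\subseteq\cP$ be the reduced closed subscheme where the $p$-curvature of $L$ is nilpotent. It is proper over $A/p$, by Lemma~\ref{L:framed} and Section~\ref{E:moduli}(c).

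\smallskip
(b) For an $A$-algebra $R$ in which $p$ is nilpotent, let $\cI(R)$ be the set of isomorphism classes of data $(L,\varphi)$, where

\quad$\bullet$ $L$ is an $R$-crystal on $(X,D)$,

\quad$\bullet$ $\varphi:L|_{\cC}\to\cG_R$ is a horizontal map, and

\quad$\bullet$ the reduction of $(L,\varphi)$ modulo $p$ is a point of $\cP$.

\noindent Since the fibers of $L$ are torsion-free, $L|_{\cC}$ is $R$-flat and agrees with the derived restriction.

\smallskip
(c) By Section~\ref{E:crys}(c), the functor $\cI\otimes_Wk$ is the formal completion of $\cP$ along $\cP^{\nil}$.
\end{Emp}

The next theorem will be proved in Section~\ref{S:pf2}.

\begin{Thm}\label{T:proper}\hfill

\smallskip
\noindent{\em(a)} The functor $\cI$ is represented by a Noetherian formal scheme.

\smallskip
\noindent{\em(b)} There is a closed formal subscheme $\cI'\subseteq\cI$ that is $p$-adic and proper over $\Spf A$, and contains every $\fo$-point of $\cI$ at which $\varphi[1/p]$ is an isomorphism.
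\end{Thm}

\begin{Emp}
{\bf Proof of Theorem~\ref{T:closed}.} Let $Z\subseteq T(\ov K)$ be the union of $T^{\red}$ and the set of irreducible points of the form $E|_C$, where $E$ is admissible and $E|_B$ is trivial.

\medskip
{\bf Step 1.} There is a projective surjective morphism $\rho:M'\to M$ induced by a family $\cG$ of semistable connections on $\cC_{M'}$.

\begin{proof}
Choose a subscheme $x\subseteq\cC$ that is finite \'etale over $W$ of degree at least $n$. Let $M'$ be the base change to $M$ of the scheme of Lemma~\ref{L:framed} for $\cF=\cO_x$. Consider a geometric point $\bigoplus N_i^{m_i}$ of $M$, with the $N_i$ stable and distinct. Since $m_i\leq n\leq\dim\Gamma(x,N_i)$, we can choose $m_i$ linearly independent functionals on each $\Gamma(x,N_i)$. They define a framing, so $\rho$ is surjective.
\end{proof}

{\bf Step 2.} The set $Z$ is Zariski closed.

\begin{proof}
By the proper mapping theorem, it suffices to show that $\rho^{-1}(Z)$ is closed. The space $\rho^{-1}(T)$ is quasi-compact and lies over the tube of $M^{\nil}$. It is therefore covered by finitely many affinoids $\on{Sp}A[1/p]$, where $\Spf A$ maps to $M'$ and $(A,\cG)$ is as in Section~\ref{E:I}. Fix one of them, and let $\cI'$ be as in Theorem~\ref{T:proper}.

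Let $(L,\varphi)$ be an $\fo$-point of $\cI'$. Since $L/\pi$ is torsion-free, so is $L[1/p]$. The locus where $L[1/p]$ is not locally free is thus finite on each local lift. It is cut out by a Fitting ideal, which is stable under the logarithmic vector fields. In characteristic zero this forces the locus to lie in the double points of the lifted divisor. In particular, $L[1/p]$ is locally free along $\cC$ and over $X\sm D$.

Pull the universal crystal back to a smooth projective lift of $B$. By the previous paragraph and flatness, we obtain a family of vector bundles with connection over the generic fiber $\cI'_K$. The locus $Z'\subseteq\cI'_K$ where this connection is trivial is Zariski closed, by semicontinuity of $H^0_{\mathrm{dR}}$. The morphism $\cI'_K\to\on{Sp}A[1/p]$ is proper \cite{Lut}, so the image $Z''$ of $Z'$ is Zariski closed. It remains to show that a point $y$ with irreducible $\cG_y[1/p]$ lies in $Z''$ if and only if $\rho(y)\in Z$.

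Suppose that $(L,\varphi)\in Z'$ lies over $y$. Then $\varphi[1/p]$ is a nonzero horizontal map between vector bundles of rank $n$ and degree zero, with irreducible target. Hence it is an isomorphism. Put $E=L^{\vee\vee}[1/p]$. It is reflexive on a regular space of dimension two, so it is an isocrystal. The map $L/\pi\to L^{\vee\vee}/\pi$ is injective with cokernel of finite length, so $E$ is admissible. Finally, $E$ agrees with $L[1/p]$ along $C$ and $B$. Thus $\rho(y)\in Z$.

Conversely, let $\cG_y[1/p]\simeq E|_C$ with $E$ admissible and trivial on $B$. Proposition~\ref{P:lattice}(b) gives an $\fo$-point of $\cI$ over $y$ at which $\varphi[1/p]$ is an isomorphism. This point lies in $\cI'$, and hence in $Z'$.
\end{proof}

{\bf Step 3.} The set $Z$ has the remaining properties.

\begin{proof}
Frobenius pullback preserves reducibility, admissibility and triviality on $B$. So $T^{\red}$ and $Z$ are stable under $V$.

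Let $E$ belong to the set (i). Then $E$ is admissible by Section~\ref{E:isoc}(c), and $E|_C$ is convergent with nilpotent residues. So $E|_C$ belongs to the set (ii), and it determines $E$ by Proposition~\ref{P:ff}.

Conversely, a point of the set (ii) has the form $E|_C$, with $E$ admissible and trivial on $B$, and it satisfies $(\Fr^{m*}E)|_C\simeq E|_C$. By Proposition~\ref{P:ff}, this isomorphism and its inverse extend to mutually inverse maps on $X$. Hence $E$ belongs to the set (i).
\end{proof}
\end{Emp}

\section{Counting local systems}

A closed subset $Z$ with $V(Z)\subseteq Z$ need not be mapped to itself by an \'etale morphism, so Theorem~\ref{T:AY}(b) does not apply to it directly. We get around this by normalization.

\begin{Prop}\label{P:count}
Let $Z\subseteq T$ be Zariski closed with $V(Z)\subseteq Z$. Then the number of fixed points of $V^m$ on $Z$ is of Lefschetz type.
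\end{Prop}

\begin{proof}
We work over $\mathbb C_p$. A \emph{$V$-space} is a reduced rigid space $Z$ with a finite morphism $g:Z\to T$ and a closed immersion
\[
\iota:Z\longrightarrow V^*Z:=T\times_{V,T}Z
\]
over $T$. Composing $\iota$ with the projection to $Z$ gives an unramified endomorphism $v$ of $Z$ that lifts $V$. Let $N_Z(m)$ be the number of fixed points of $v^m$; it is finite. A reduced closed subspace of a $V$-space that is stable under $v$ is again a $V$-space.

We show by induction on $d=\dim Z$ that $N_Z$ is of Lefschetz type for every $V$-space $Z$.

\medskip
{\bf Step 1.} Assume that $Z$ is normal of pure dimension $d$. Then so is $V^*Z$, because $V$ is \'etale. Hence $\iota$ is an open and closed immersion, and $\cF=g_*\mathbb Q_\ell$ is a direct summand of $V^*\cF$. Let $a:\cF\to V^*\cF$ be the inclusion.

The stalk $\cF_x$ has the basis $g^{-1}(x)$, and $a$ sends a basis vector $z$ to $v(z)$. Applying Theorem~\ref{T:AY}(b) to the $m$-th iterate of $a$, we get
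\[
N_Z(m)=\sum_i(-1)^i\Tr\big((a_!)^m,H^i_c(T,\cF)\big).
\]
So $\exp\sum_m N_Z(m)t^m/m$ is a rational function. It lies in $1+t\mathbb Z[[t]]$, since $N_Z$ counts fixed points of the iterates of a map. By Fatou's lemma, its reciprocal zeros and poles are algebraic integers. Thus $N_Z$ is of Lefschetz type.

\medskip
{\bf Step 2.} In general, let $Z_d$ be the union of the $d$-dimensional components of $Z$, and let $\nu:\widetilde Z\to Z$ be the normalization of $Z_d$. Since $v$ is unramified, it preserves $Z_d$. The map $\iota$ identifies $Z_d$ with a union of irreducible components of $V^*Z_d$. Normalization commutes with \'etale base change, so $\widetilde Z$ is a $V$-space as in Step~1.

Call a point of $Z$ \emph{bad} if $Z$ is not normal of dimension $d$ there. If $v^m(z)=z$, then $v^m$ induces a surjective endomorphism of the Noetherian ring $\widehat\cO_{Z,z}$, hence an automorphism. So $v$ is an isomorphism on the completed local rings along the orbit of $z$. Therefore the set of bad periodic points is stable under $v$, and so is its Zariski closure $Z'$.

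Both $Z'$ and $\nu^{-1}(Z')$ have dimension less than $d$, and $\nu$ is bijective over every periodic point outside $Z'$. Hence
\[
N_Z=N_{\widetilde Z}-N_{\nu^{-1}(Z')}+N_{Z'},
\]
and the induction is complete.
\end{proof}

\begin{Prop}\label{P:reduce}
Given $U$ and $f$, there are a geometrically connected pair $(X,D)$ of dimension two and a smooth projective curve $B\subseteq X\sm D$ with the following property. The set $\on{Loc}_n(U,f)$ is in $\Fr$-equivariant bijection with the set of irreducible rank $n$ local systems on $\ov X\sm\ov D$ that are unipotent along $D$ and trivial on $\ov B$.
\end{Prop}

\begin{proof}
Let $Y$, $D_Y$ and $G$ be as in Section~\ref{E:ram}, and put $Y^\circ=Y\sm D_Y$.

\medskip
{\bf Step 1.} The morphism $Y^\circ/G\to U$ is proper with normal source. It is a finite universal homeomorphism over an open subset of $U$ whose complement has codimension at least two. By purity, it induces an isomorphism of geometric fundamental groups. So local systems on $\ov U$ are the same as $G$-equivariant local systems on $\ov Y{}^\circ$ for which every stabilizer $G_y$ acts trivially on the fiber at $y$.

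For a subgroup of $G$, the action on the fibers is locally constant along its fixed locus. Hence it suffices to impose the last condition at the geometric points above a finite set $\Xi$ of closed points.

\medskip
{\bf Step 2.} By the Godeaux--Serre construction \cite{Se} and Bertini's theorem over $k$ \cite{Po1}, there is a smooth complete intersection $P$ over $k$, of dimension at least three, on which $G$ acts freely. Put $X_1=(Y\times P)/G$, and let $D_1$ be the image of $D_Y\times P$. Then $X_1$ is smooth, projective and geometrically connected, and $D_1$ has normal crossings. After blowing up strata we may assume that they are simple. This affects neither $X_1\sm D_1$ nor unipotence along $D_1$.

Since $\ov P$ is proper and simply connected, local systems on $\ov X_1\sm\ov D_1$ are the same as $G$-equivariant local systems on $\ov Y{}^\circ$. Unipotence along $D_1$ corresponds to unipotence along $D_Y$.

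Let $P_1\subseteq X_1\sm D_1$ be the reduced image of $\Xi\times P$. It is smooth and projective, and its geometric components are the varieties $\ov P/G_y$, with fundamental groups $G_y$. So the condition of Step~1 says that the local system is trivial on $\ov P_1$. By the Lefschetz theorem, this is equivalent to triviality on $\ov B$, where $B\subseteq P_1$ is a smooth complete intersection curve.

\medskip
{\bf Step 3.} By \cite{Po1,Po2}, we can cut $X_1$ successively by smooth ample divisors that contain $B$ and are transversal to the strata of $D_1$, until we reach a surface $X$. Put $D=X\cap D_1$. By \cite[Theorem~1.1]{EK}, the tame fundamental groups of $\ov X\sm\ov D$ and $\ov X_1\sm\ov D_1$ are isomorphic. The surface meets every geometric component of $D_1$ transversally, so the conditions of unipotence agree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Choose $(X,D)$ and $B$ as in Proposition~\ref{P:reduce}, and $C$ as in Section~\ref{E:curve}. By Lemma~\ref{L:comp} and Theorem~\ref{T:closed},
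\[
N(m)=N_Z(m)-N_{T^{\red}}(m).
\]
The right-hand side is finite and does not involve $\ell$. It is of Lefschetz type by Proposition~\ref{P:count}.
\end{proof}

\section{Completion of proofs, I}\label{S:pf1}

\begin{proof}[Proof of Proposition~\ref{P:lattice}]
(a) Start with a lattice $L$ whose reduction is torsion-free. If $L/\pi$ is not semistable, replace $L$ by the preimage of the maximal destabilizing invariant subsheaf. The result is again a lattice with torsion-free reduction. This is Langton's algorithm, which we run first for slope stability and then for Gieseker stability.

The analysis of the algorithm in \cite[proof of Theorem~2.B.1]{HL} uses only Harder--Narasimhan filtrations on the special fiber and kernels of maps to sheaves on it. It therefore applies to crystals (compare \cite[\S5]{La2} and \cite{ES}). It shows that if the algorithm does not stop, then after finitely many steps it produces a chain
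\[
L=L^0\supset L^1\supset L^2\supset\cdots
\]
with the following property: each $L/L^j$ with $j\geq1$ is flat over $\fo/\pi^j$, and its reduction is a fixed torsion-free sheaf of rank $r$, where $0<r<n$.

In that case $\varprojlim\,(L/L^j)|_{\cC}$ is an $\fo$-flat quotient connection of $L|_{\cC}$ of rank $r$. This contradicts the irreducibility of $E|_C$.

\smallskip
(b) Take $L$ as in (a), and rescale it so that $\varphi(L|_{\cC})\subseteq\cG$. Let $\delta\geq0$ be the colength of this inclusion at the generic point of the special fiber of $\cC_{\fo}$.

Suppose that $\varphi$ modulo $\pi$ kills a critical subsheaf of $L/\pi$ over $\ov k$. The sum $N$ of all such subsheaves is critical, is killed by $\varphi$, and is defined over $\fo/\pi$. Let $L'\subseteq L$ be the preimage of $N$, and put $L_1=\pi^{-1}L'$.

Then $\varphi(L_1|_{\cC})\subseteq\cG$. The reduction $L_1/\pi$ is an extension of $N$ by $(L/\pi)/N$, so it is semistable. Since $L_1/L\simeq N$, passing from $L$ to $L_1$ lowers $\delta$ by $\on{rk}N>0$. After finitely many steps we reach a framed connection.
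\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:ff}]
By Proposition~\ref{P:lattice}(a), there are lattices $L_1\subseteq E_1$ and $L_2\subseteq E_2^\vee$ whose reductions lie in $\fB$. Let $\cH\in\Crys(X,\fo)$ be the derived dual of $L_1\otimes^{\mathbf L}L_2$, and put
\[
\mathcal K=\on{fib}\big(R\Gamma_{\mathrm{crys}}(X,\cH)\to R\Gamma_{\mathrm{crys}}(C,\cH|_C)\big).
\]
In degree zero, the two terms are the modules of horizontal pairings of $L_1$ with $L_2$, on $X$ and on $C$. After inverting $p$, they become the two Hom spaces of the proposition. So it suffices to show that $H^j(\mathcal K)=0$ for $j\leq1$.

Put $\cH_0=\cH/\pi$ and $\cN^i=\ker\big(\Omega^i_X(\log D)\to\Omega^i_C(\log D)\big)$. By Section~\ref{E:crys}(c), the complex $\mathcal K/\pi$ has a filtration with graded pieces
\[
R\Gamma(X,\cH_0\otimes^{\mathbf L}\cN^i)[-i],\qquad i=0,1,2 .
\]
In particular $\mathcal K$, being $\pi$-complete, is a perfect complex over $\fo$. It suffices to show that each graded piece has no cohomology in degrees $\leq1$.

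For $i=0$ we have $\cN^0=\cO(-C)$, and we apply (C1).

For $i=1$, the sheaf $\cN^1$ is an extension of $\cO_C(-C)$ by $\Omega(-C)$, and $\cO_C(-C)$ is the cokernel of $\cO(-2C)\to\cO(-C)$. So (C1) gives $H^j(X,\cH_0\otimes^{\mathbf L}\cN^1)=0$ for $j\leq0$.

For $i=2$, the sheaf $\cN^2$ is invertible and $\cH_0$ lies in degrees $\geq0$.
\end{proof}

\section{Completion of proofs, II}\label{S:pf2}

In this section we prove Theorem~\ref{T:proper}. Part (a) follows the usual pattern of representability arguments in derived geometry \cite[Chapters~17--18]{Lu}.

\begin{Emp}\label{E:def}
{\bf Deformation theory.}

\smallskip
(a) For a point of $\cI(R)$, let $\fa\subseteq R$ be the ideal containing $p$ that cuts out the preimage of $\cP^{\nil}$ in $\Spec R/p$. It is nilpotent. Let $\cI_j\subseteq\cI$ be the subfunctor where $\fa^j=0$. Then $\cI=\bigcup_j\cI_j$ and $\cI_1=\cP^{\nil}$.

Both parts of the theorem are proved over affine opens of $\cP$. We fix one, replace $\cI$ by the corresponding open subfunctor, and write $\cI_1=\Spec\Lambda_1$.

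\smallskip
(b) Extend $\cI$ to animated $A$-algebras $R$ in which $p$ is nilpotent. A point is an object $L\in\Crys(X,R)$ with a map $L|_C\to\cG_R$ in $\Crys(C,R)$, whose base change to $\pi_0(R)/p$ is a point of $\cP$.

On discrete rings we recover the original functor. Indeed, a flat finitely presented module on a smooth $R$-scheme is perfect, and the property of being a flat module in degree zero can be checked modulo a nilpotent ideal of $R$.

The functor $\on{Perf}$ is infinitesimally cohesive \cite[\S16.2]{Lu}, and this property passes to limits. Hence $\cI$ is infinitesimally cohesive.

\smallskip
(c) Let $(L,\varphi)$ be the universal point over $\Lambda_1$, and put
\[
\cT=\on{Cone}\big(R\Hom_{\Crys}(L,L)\xrightarrow{\ \varphi\ }R\Hom_{\Crys}(L|_C,\cG_{\Lambda_1})\big).
\]
By Section~\ref{E:crys}(c), this is a perfect complex over $\Lambda_1$, and its formation commutes with base change and with tensoring by modules. For a point of $\cI(R)$ and a connective $R/\fa$-module $N$, the lifts of the point to $R\oplus N$ form the space $\Omega^\infty(\cT\otimes_{\Lambda_1}N)$.

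Framed connections have no infinitesimal automorphisms, so the fibers of $\cT$ have no cohomology in negative degrees. Hence the dual complex $\mathbb L=\cT^\vee$ is connective.
\end{Emp}

\begin{proof}[Proof of Theorem~\ref{T:proper}(a)]
We show by induction that $\cI_j=\Spec\Lambda_j$, with $\Lambda_j$ of finite type over $A/p^j$.

\medskip
{\bf Step 1.} Suppose that $\Lambda_j$ has been constructed. Let $\mathbb L'$ be the cone of the canonical map
\[
\mathbb L\longrightarrow\mathbb L_{\Lambda_j/A}\otimes^{\mathbf L}_{\Lambda_j}\Lambda_1 .
\]
It is connective, with finitely generated cohomology. By Sections~\ref{E:def}(b) and~(c), for a $\Lambda_1$-module $N$ the space $\on{Maps}(\mathbb L',N[1])$ classifies square-zero extensions of the $A$-algebra $\Lambda_j$ by $N$, together with a lift of the universal point.

The group $\Hom(H^0(\mathbb L'),N)$ consists of the derivations $\Lambda_j\to N$ that induce the trivial deformation of the universal point. It vanishes because $\Spec\Lambda_j\to\cI$ is a monomorphism. So $H^0(\mathbb L')=0$, and the above space is the set $\Hom(N_0,N)$, where $N_0=H^{-1}(\mathbb L')$.

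Let $\Lambda_{j+1}$ be the extension of $\Lambda_j$ by $N_0$ that corresponds to the identity map. It is of finite type and carries a point of $\cI$.

\medskip
{\bf Step 2.} In $\Lambda_{j+1}$ we have $\fa^j=N_0$. Indeed, $\fa^j\subseteq N_0$ since $\fa^j=0$ in $\Lambda_j$. The point over $\Lambda_{j+1}/\fa^j$ lies in $\cI_j$, so it is induced by a map $\Lambda_j\to\Lambda_{j+1}/\fa^j$. This map is a section of the projection. Hence the extension with lift classified by $N_0\to N_0/\fa^j$ is trivial, and $N_0/\fa^j=0$.

As $N_0$ is a $\Lambda_1$-module, it follows that $\fa^{j+1}=0$ in $\Lambda_{j+1}$.

\medskip
{\bf Step 3.} The ring $\Lambda_{j+1}$ represents $\cI_{j+1}$. Indeed, a point $\xi\in\cI_{j+1}(R)$ determines a unique map $\Lambda_j\to R/\fa^j$. The fiber product
\[
R'=\Lambda_j\times_{R/\fa^j}R
\]
is a square-zero extension of $\Lambda_j$ by the $\Lambda_1$-module $N=\fa^j$. Lifts of the universal point to $R'$, and lifts of its image over $R/\fa^j$ to $R$, are null-homotopies of the same element of $\cT\otimes N[1]$. So $\xi$ determines a lift to $R'$. By Step~1, this lift is induced by a unique map of extensions $\Lambda_{j+1}\to R'$.

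By Step~2, every map $\Lambda_{j+1}\to R$ inducing $\xi$ sends $N_0$ into $\fa^j$, and so arises from such a map of extensions. This proves existence and uniqueness.

\medskip
{\bf Step 4.} We have $\Lambda_j=\Lambda_{j+1}/\fa^j$ for all $j$. By \cite[$0_{\mathrm I}$, \S7.2]{EGA}, the ring $\Lambda=\varprojlim\Lambda_j$ is Noetherian and $\fa$-adically complete, with $\Lambda/\fa^j=\Lambda_j$. Thus $\cI=\Spf\Lambda$. These affine pieces represent open subfunctors, so they glue.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:proper}(b)]
Let $\Spf\Lambda\subseteq\cI$ be as above. By Grothendieck's existence theorem, the universal $L|_{\cC}$ comes from a $\Lambda$-flat connection $L_{\cC}$ on the scheme $\cC_\Lambda$, and $\varphi$ comes from a map $L_{\cC}\to\cG_\Lambda$.

Let $O\subseteq\Spec\Lambda[1/p]$ be the largest open subscheme over which $\varphi$ is an isomorphism. Let $\Spec\Lambda'$ be its schematic closure in $\Spec\Lambda$. These constructions commute with flat base change, so the $\Spf\Lambda'$ glue to a closed formal subscheme $\cI'\subseteq\cI$. Since $\cG$ is flat, $O$ contains every point over whose residue field $\varphi$ is an isomorphism. Hence $\cI'$ contains the required $\fo$-points.

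\medskip
We claim that $\fa$ is nilpotent in $\Lambda'/p$. Let $\fp$ be a prime of $\Lambda'$ that is minimal over $p$; we must show that $\fa\subseteq\fp$.

By Section~\ref{E:I}(c), the ring $\Lambda/p$ is the completion of an affine open of $\cP$. So $\fp$ defines a point of $\cP$, and hence a torsion-free connection $L_\fp$ on $X$ over the residue field of $\fp$. Its restriction to $C$ is the fiber of $L_{\cC}$ at $\fp$. The inclusion $\fa\subseteq\fp$ means exactly that $L_\fp$ has nilpotent $p$-curvature.

The ring $\Lambda'$ has no $p$-torsion, and its minimal primes lie in $O$. So there is a discrete valuation ring $R$ with a map $\Spec R\to\Spec\Lambda'$ that sends the closed point to $\fp$ and the generic point into $O$. At the generic point of the special fiber of $\cC_R$, the map $\varphi$ exhibits $L_{\cC}$ and $\cG$ as two invariant lattices in the same connection. Their reductions therefore have the same Jordan--H\"older constituents.

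The reduction of $\cG$ has nilpotent $p$-curvature. Hence so does $L_\fp|_C$ at the generic point of the curve. By Lemma~\ref{L:nilp}, the $p$-curvature of $L_\fp$ is nilpotent. This proves the claim.

\medskip
By the claim, $\cI'$ is a $p$-adic formal scheme, and $\cI'\otimes_Wk$ is a closed subscheme of $\cP$ supported on $\cP^{\nil}$. Since $\cP^{\nil}$ is proper over $A/p$, the morphism $\cI'\to\Spf A$ is proper.
\end{proof}

\appendix
\section{The categorical trace on local systems}

The following result may be known to experts. Weights are used in a similar way by Gaitsgory, Lin and Reeves \cite{GLR}.

\begin{Prop}\label{P:trace}
Let $\Sigma$ be a $\Fr$-stable set of periodic irreducible local systems on $\ov U$. Let $\Shv(\ov U)_\Sigma$ be the subcategory they generate under shifts and colimits. Then $\Tr(\Shv(\ov U)_\Sigma,\Fr_*^m)$ is concentrated in degree zero and has a basis indexed by the fixed points of $\Fr^m$ on $\Sigma$.
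\end{Prop}

\begin{proof}
Enlarging $k$, we may assume that $m=1$. Traces commute with filtered unions of compactly generated subcategories, so we may assume that $\Sigma$ is finite.

The sum over each $\Fr$-orbit in $\Sigma$ underlies an irreducible Weil sheaf, which is pure of weight zero after a twist \cite{Laf,De3}. So $\mathcal L=\bigoplus_{\mathcal M\in\Sigma}\mathcal M$ has a pure Weil structure. This structure defines an automorphism $\phi$ of the DG algebra $\mathsf A=R\Hom(\mathcal L,\mathcal L)$, and the trace is the twisted Hochschild complex $HH(\mathsf A,\mathsf A_\phi)$.

Put $\mathsf S=\tau^{\leq0}\mathsf A=\prod_\Sigma\Ql$ and $\ov{\mathsf A}=\on{Cone}(\mathsf S\to\mathsf A)$. Since $U$ is smooth, $H^i(\mathsf A)$ has weights at least $i$ \cite[\S3.3]{De1}. Thus $\ov{\mathsf A}$ has strictly positive weights.

Let $\mathsf C$ be the cone of $HH(\mathsf S,\mathsf S_\phi)\to HH(\mathsf A,\mathsf A_\phi)$. The normalized bar construction over the semisimple algebra $\mathsf S$ gives $\mathsf C$ an exhaustive $\phi$-equivariant filtration. Its graded pieces are cyclic tensor products over $\mathsf S$, each containing at least one factor $\ov{\mathsf A}$. Hence $\phi$ acts locally finitely on $H^*(\mathsf C)$, with strictly positive weights.

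On the other hand, by cyclicity of the trace, $\phi$ acts as the identity on the cohomology of both Hochschild complexes. So it acts unipotently on $H^*(\mathsf C)$, and $\mathsf C=0$. Finally, $HH(\mathsf S,\mathsf S_\phi)$ lies in degree zero, with a basis indexed by the idempotents of $\mathsf S$ that are primitive and fixed by $\phi$.
\end{proof}

\begin{thebibliography}{GLR}

\bibitem[Ab]{Ab} T.~Abe, \emph{Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. 31 (2018).

\bibitem[AE]{AE} T.~Abe and H.~Esnault, \emph{A Lefschetz theorem for overconvergent isocrystals with Frobenius structure}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem[AY1]{AY1} T.~Abe and H.~Yu, \emph{Open Lefschetz formula with coefficients for rigid spaces}, arXiv:2612.36460.

\bibitem[AY2]{AY2} T.~Abe and H.~Yu, \emph{A Lefschetz fixed-point formula for moduli of isocrystals}, arXiv:2612.37293.

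\bibitem[De1]{De1} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[De2]{De2} P.~Deligne, \emph{Comptage de faisceaux $\ell$-adiques}, Ast\'erisque 369 (2015).

\bibitem[De3]{De3} P.~Deligne, \emph{Finitude de l'extension de $\mathbb Q$ engendr\'ee par des traces de Frobenius, en caract\'eristique finie}, Mosc. Math. J. 12 (2012).

\bibitem[DF]{DF} P.~Deligne and Y.~Flicker, \emph{Counting local systems with principal unipotent local monodromy}, Ann. of Math. 178 (2013).

\bibitem[vD]{vD} R.~van Dobben de Bruyn, \emph{A variety that cannot be dominated by one that lifts}, Duke Math. J. 170 (2021).

\bibitem[Dr1]{Dr1} V.~Drinfeld, \emph{The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field}, Funct. Anal. Appl. 15 (1981).

\bibitem[Dr2]{Dr2} V.~Drinfeld, \emph{On a conjecture of Deligne}, Mosc. Math. J. 12 (2012).

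\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique I, III}, Publ. Math. IH\'ES 4, 11, 17.

\bibitem[EK]{EK} H.~Esnault and L.~Kindler, \emph{Lefschetz theorems for tamely ramified coverings}, Proc. Amer. Math. Soc. 144 (2016).

\bibitem[ES]{ES} H.~Esnault and A.~Shiho, \emph{Convergent isocrystals on simply connected varieties}, Ann. Inst. Fourier 68 (2018).

\bibitem[GLR]{GLR} D.~Gaitsgory, K.~Lin and W.~Reeves, \emph{On the excursion algebra}, arXiv:2602.11343.

\bibitem[GV]{GV} D.~Gaitsgory and Y.~Varshavsky, \emph{Local terms for the categorical trace}, Adv. Math. 470 (2025).

\bibitem[HL]{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier 47 (1997).

\bibitem[Ka]{Ka} K.~Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in: Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

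\bibitem[Ke1]{Ke1} K.~Kedlaya, \emph{Semistable reduction for overconvergent $F$-isocrystals I}, Compos. Math. 143 (2007).

\bibitem[Ke2]{Ke2} K.~Kedlaya, \emph{\'Etale and crystalline companions, I}, \'Epijournal G\'eom. Alg\'ebrique 6 (2022).

\bibitem[Ke3]{Ke3} K.~Kedlaya, \emph{\'Etale and crystalline companions, II}, arXiv:2008.13053.

\bibitem[Ki]{Ki} A.~King, \emph{Moduli of representations of finite dimensional algebras}, Quart. J. Math. 45 (1994).

\bibitem[Laf]{Laf} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[La1]{La1} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem[La2]{La2} A.~Langer, \emph{Semistable modules over Lie algebroids in positive characteristic}, Doc. Math. 19 (2014).

\bibitem[La3]{La3} A.~Langer, \emph{Moduli spaces of semistable modules over Lie algebroids}, arXiv:2107.03128.

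\bibitem[Lu]{Lu} J.~Lurie, \emph{Spectral algebraic geometry}, 2018.

\bibitem[L\"u]{Lut} W.~L\"utkebohmert, \emph{Formal-algebraic and rigid-analytic geometry}, Math. Ann. 286 (1990).

\bibitem[OS]{OS} G.~Oh and K.~Shimizu, \emph{Moduli stacks of crystals and isocrystals}, arXiv:2504.14801.

\bibitem[Po1]{Po1} B.~Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. 160 (2004).

\bibitem[Po2]{Po2} B.~Poonen, \emph{Smooth hypersurface sections containing a given subscheme over a finite field}, Math. Res. Lett. 15 (2008).

\bibitem[Se]{Se} J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico, 1958.

\bibitem[Ses]{Ses} C.~S.~Seshadri, \emph{Geometric reductivity over arbitrary base}, Adv. Math. 26 (1977).

\bibitem[Sh]{Sh} A.~Shiho, \emph{Crystalline fundamental groups I}, J. Math. Sci. Univ. Tokyo 7 (2000).

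\bibitem[Si]{Si} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES 79 (1994).

\bibitem[Yu]{Yu} H.~Yu, \emph{Comptage des syst\`emes locaux $\ell$-adiques sur une courbe}, Ann. of Math. 197 (2023).

\end{thebibliography}

\end{document}
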